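\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}} \def\R{\mathbb{R}}
\def\A{\mathbb{A}} \def\E{\mathbb{E}} \def\F{\mathfrak{F}}
\def\cB{\mathcal{B}} \def\cC{\mathcal{C}} \def\cE{\mathcal{E}}
\def\cH{\mathcal{H}} \def\cJ{\mathcal{J}} \def\cO{\mathcal{O}}
\def\cS{\mathcal{S}} \def\cV{\mathcal{V}} \def\cY{\mathcal{Y}}
\def\eps{\varepsilon} \def\la{\langle} \def\ra{\rangle}
\DeclareMathOperator{\ch}{ch} \DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Symplectic $4$--manifolds and almost flat instantons]{Symplectic $4$--manifolds with $\chi=\sigma=0$ and almost flat instantons}
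\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $4$--manifold with a free circle action which is homotopy equivalent to a symplectic manifold is itself symplectic, and that its orbit space fibers over the circle. The proof produces almost flat instantons of large rank on every minimal symplectic $4$--manifold with $\chi=\sigma=0$ and $b^+>1$. In particular, all these manifolds are symplectically aspherical.
\end{abstract}

\maketitle

\section{Introduction and main results}

As a rule, the homotopy type of a $4$--manifold determines neither whether it is symplectic nor whether its canonical class vanishes. Knot surgery on the $K3$ surface \cite{FS98} changes both. For manifolds with a free circle action, on the other hand, both questions have a topological answer. Friedl and Vidussi showed that a symplectic form forces the orbit space to fiber over the circle \cite{FV11a,FV13}, and that $K=0$ forces it to be a torus bundle \cite{FV11b}. Their proofs start from the formulas of Baldridge \cite{Ba03} and Meng--Taubes \cite{MT96}, which express the Seiberg--Witten invariants through an Alexander polynomial. These formulas need a smooth action, so they say nothing about other smooth structures on the same manifold. We will show that the homotopy type alone is responsible for the fibration.

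All manifolds below are smooth, closed, connected and oriented. A class in $H^1(N;\R)$, for $N$ a $3$--manifold, is \emph{fibered} if it is represented by a nowhere vanishing closed $1$--form. For a principal circle bundle $p\colon M\to N$ we write $p_*\colon H^2(M)\to H^1(N)$ for integration along the fiber.

\begin{thm}\label{main}
Let $p\colon M\to N$ be a principal circle bundle over a $3$--manifold, and let $(X,\omega)$ be a symplectic $4$--manifold homotopy equivalent to $M$. Identify their cohomology rings. Then $p_*[\omega]$ is fibered, and $M$ has a symplectic form in the class $[\omega]$. If some finite cover of $M$ has $b_1\geq 3$, the canonical classes of the two forms agree modulo torsion.
\end{thm}

Thus if $N$ does not fiber, no smooth structure on $S^1\times N$ is symplectic. Likewise every symplectic manifold homotopy equivalent to $T^4$ has $K=0$.

Theorem \ref{main} comes from two results in which no circle action appears. They use only that the Euler characteristic and the signature vanish, in which case $b^+=b^-=b_1-1$.

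\begin{thm}\label{asph}
Let $X$ be a minimal symplectic $4$--manifold with $\chi=\sigma=0$ and $b^+>1$. Then the Hurewicz map $\pi_2(X)\to H_2(X;\Q)$ is zero. In particular $X$ is symplectically aspherical, and its fundamental class is nonzero in $H_4(\pi_1(X);\Q)$.
\end{thm}

We call a spin$^c$ structure \emph{basic} if one of its Seiberg--Witten invariants, with insertions from $H_0$ and $H_1$ allowed, is nonzero. The \emph{Seiberg--Witten polynomial} is $\sum SW(\mathfrak s)\,[c_1(\mathfrak s)]\in\Z[H^2/\mathrm{torsion}]$.

\begin{thm}\label{cob}
Let $X$ be as in Theorem \ref{asph}, and let $M$ be smoothly $s$--cobordant to $X$. Suppose that the first Chern classes of the basic spin$^c$ structures of $X$ and of $M$ together span an isotropic subspace of $H^2(X;\Q)$. Then $X$ and $M$ have the same Seiberg--Witten polynomial, up to sign.
\end{thm}

The main step is Theorem \ref{flat}. It says that $X$ has $U(r)$ instanton moduli spaces with nonzero fundamental class whose energy is $O(1/r)$. For large $r$ these instantons are almost flat, and we show that they cannot distinguish $s$--cobordant manifolds. A relation between the ranks $r$ and $r+1$ then recovers the Seiberg--Witten polynomial from them.

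\begin{remark}
\begin{enumerate}
\item The case $X=M$ of Theorem \ref{main} is \cite{FV11a,FV13}, and we use the vanishing theorem for Alexander polynomials from \cite{FV13}. The closest earlier rigidity result without a circle action that we know of is due to Ruberman and Strle \cite{RS00}. It determines the invariant of a spin structure on a homology $4$--torus modulo $2$.
\item The relation between consecutive ranks comes from non-abelian monopoles, following Pidstrigach--Tyurin \cite{PT95}, Okonek--Teleman \cite{OT96} and Feehan--Leness \cite{FL01}. The higher rank program, and the vanishing argument which we adapt in Step 2 of Proposition \ref{rel}, are due to Zentner \cite{Ze09}. Relations of this shape on algebraic surfaces are due to Mochizuki \cite{Mo09} and Joyce \cite{Jo21}. We deal with bubbling by homotopy theory, in the spirit of \cite{BF04}, and we use no gluing theorem for bubbles.
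\item The use of almost flat bundles to prove homotopy invariance goes back, for linear operators, to \cite{CGM90,HS92}.
\end{enumerate}
\end{remark}

\section{Proofs and discussion}

We first set up a class of perturbed equations and derive the relation between consecutive ranks. We then use it to find almost flat instantons, and we prove Theorems \ref{asph}, \ref{cob} and \ref{main} in this order.

\subsection{Equations on Uhlenbeck spaces}

Let $Y$ be a $4$--manifold with $\chi=\sigma=0$ and $b^+>1$, equipped with a spin$^c$ structure with $c_1(S^+)=-K$ and a spin$^c$ connection. We use a metric for which no nonzero rational class is anti-self-dual \cite[Section 4.3]{DK90}. Clifford multiplication identifies imaginary self-dual forms with traceless Hermitian endomorphisms of $S^+$. Let $\cH$ be the space of harmonic ones.

For a unitary connection $A$ on $E$, let $\F_A$ be the action of $F_A^+$ on $S^+\otimes E$. For a section $\Psi$ of $S^+\otimes E$, let $\mu(\Psi)$ be the part of $\Psi\Psi^*$ that is traceless on $S^+$. Pointwise norms are Hilbert--Schmidt norms, and $\|\cdot\|$ is the $L^2$ norm. The Weitzenb\"ock formula gives
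\begin{equation}\label{weitz}
\la \F_A,\mu(\Psi)\ra\leq \|D_A\Psi\|^2+C\|\Psi\|^2 .
\end{equation}

A \emph{type} is a Chern character $v=(r,c,h)$ with $r\geq1$, $c\in H^2(Y;\Z)$ and $h\in c^2/2+\Z$. Put $\delta(v)=c^2-2rh$. On a bundle of type $v$ the traceless part $F$ of the curvature satisfies
\begin{equation}\label{cw}
\|F^-\|^2-\|F^+\|^2=4\pi^2\delta(v)/r .
\end{equation}
Let $\cC(v)$ be the set of isomorphism classes of pairs $(A,\Psi)$ of class $W^{1,8}$ on bundles of type $(r,c,h+\ell)$, for all $\ell\geq0$. We call $\ell$ the \emph{level}. Let $\cB(v)$ be the subset where $\Psi=0$. We write $E_\Psi$ for the smallest parallel subbundle containing $\Psi$. The stabilizer of $(A,\Psi)$ is the group of parallel unitary automorphisms of $E_\Psi^\perp$, and the pair is \emph{free} if $E_\Psi=E$.

A subset of $\cC(v)$ is \emph{bounded} if $\|\F_A\|_{L^8}+\|D_A\Psi\|_{L^8}+\|\Psi\|_{L^\infty}$ is bounded on it. As $\la\mu(\Psi)\Psi,\Psi\ra\geq0$, Moser iteration shows that it suffices to bound $\|\F_A-\mu(\Psi)\|_{L^8}$, $\|D_A\Psi\|_{L^8}$ and $\|\Psi\|$. By Uhlenbeck's theorems (\cite{Uh82,Uh85}, cf.\ \cite[Section 3]{Kr05}), a bounded sequence has a subsequence which converges modulo gauge, weakly in $W^{1,8}_{loc}$ off a finite set, and the limit extends to an element of $\cC(v)$. Only anti-self-dual curvature can concentrate. So by \eqref{cw} the level goes up, unless the finite set can be taken empty.

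We forget the positions of the bubbles. Define the distance between two pairs as the infimum of
\[ \|A-g^*A'\|_{L^2(Y\setminus B)}+\|\Psi-g^*\Psi'\|+(\text{sum of the radii of }B). \]
Here $B$ is a finite union of balls, and $g$ is a measurable unitary isomorphism which is $W^{2,8}$ off $B$. If the distance is zero, then after cutting off near $B$ the maps $g$ subconverge in $W^{1,2}$ to a parallel isomorphism. So this is a metric, and it induces the above convergence on bounded sets. We give $\cC(v)$ the direct limit topology of its closed bounded sets, which are compact. Parallel projections subconverge along convergent sequences, so the condition $\rk E_\Psi\leq j$ is closed.

For $x=(A,\Psi)$, consider the $L^8$ sections of the bundle in which $(\F_A,D_A\Psi)$ takes values. Let $\cE_x$ consist of those fixed by the stabilizer, and $\cE'_x\subset\cE_x$ of those which involve only $E_\Psi$. We topologize $\cE$ by adding $\|s-g^*s'\|_{L^8}$ to the distance.

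\begin{lemma}\label{ext}
A bounded continuous section of $\cE$ or $\cE'$ over a closed subset of $\cC(v)\times\R^k$ extends to the whole space, with the same bound.
\end{lemma}

\begin{proof}
The Tietze theorem holds for Banach bundles in the sense of Fell over compact spaces \cite[II.14.8 and Appendix C]{FD88}. We apply it to an exhaustion by bounded sets. Two axioms need comment. Addition is continuous, because two sequences of identifications exhibiting $x_i\to x$ differ in the limit by an element of the stabilizer of $x$. The projection is open, because every $s\in\cE_x$ is a limit of elements of $\cE_{x_i}$: transport $s$ to $x_i$ and average over the stabilizer of $x_i$, whose elements subconverge to the stabilizer of $x$. For $\cE'$ we use instead the projections onto $E_{\Psi_i}$. They subconverge to a projection whose image contains $E_\Psi$.
\end{proof}

A \emph{system} on an open subset of $\cC(v)\times\R^k$ is a set of equations
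\[ (\F_A-\mu(\Psi),\,D_A\Psi)=P(A,\Psi,z),\qquad Q(A,\Psi,z)=0 \]
with compact solution set. Here $P$ is a continuous section of $\cE$ which is bounded where $z$ is bounded, and $Q$ is a continuous section of an oriented vector bundle of finite rank. Systems on $\cB(v)\times\R^k$ are defined by omitting the Dirac equation. A \emph{homotopy} is a family of systems over $[0,1]$ with compact total solution set. To \emph{stabilize} is to add unknowns $z'\in\R^{k'}$ and equations $\psi(z')=0$, where $\psi$ is a smooth proper self-map of $\R^{k'}$ of nonzero degree. A system is \emph{null} if some stabilization is homotopic to a system without solutions. It is \emph{bubble-free} if all its solutions have level zero.

Approximate solutions near the solution set form a bounded set. Hence a small change of $(P,Q)$ there gives a homotopic system, whose solutions are close to the old ones. On each level, the free pairs and the irreducible connections form Banach manifolds. As charts we take $L^8$ balls in Coulomb slices; on bounded subsets the $L^8$ topology agrees with ours. Using bump functions of the $L^8$ norm and sections that are constant in a slice, we can approximate $(P,Q)$ near any compact subset of a level by sections that are smooth as well as continuous in our sense. Such sections have compact derivative, so the equations become Fredholm. Their determinant line is orientable \cite{Do87}. A bubble-free system on free pairs, or on irreducible connections, therefore has a fundamental class in the rational homology of level zero.

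\begin{lemma}\label{loc}
Let $\cY$ be relatively open in a closed set $\overline\cY$. Let $(P_t,Q_t)$ be a deformation of the restriction of a system to $\cY$, whose solutions for all $t\in[0,1]$ form a compact set $Z\subset\cY$. Then the equations have a bounded deformation on the whole space, supported in any given neighborhood of $Z$ and trivial on $\overline\cY\setminus\cY$, with the following property. At its end the solutions in $\cY$, and the equations on $\cY$ near them, are those of $(P_1,Q_1)$. If $P_t-P_0$ lies in $\cE'$, so does its extension.
\end{lemma}

\begin{proof}
Let $\varphi$ be a cutoff function equal to $1$ near $Z$. At $x\in\cY$ use the equations of time $t\varphi(x)$. Their solutions lie in $Z$, where $\varphi=1$. Extend the change by Lemma \ref{ext}, and cut off again.
\end{proof}

\begin{lemma}\label{obs}
Consider a bubble-free system defined on all free pairs, or on all irreducible connections, with $Q$ vector valued. If its fundamental class vanishes, it is null.
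\end{lemma}

\begin{proof}
Write the system as $s=0$, and make it smooth and transverse near its solution set $Z$. By general position in infinite dimensions, $Z$ lies in a compact finite dimensional submanifold $Z'$ of level zero in which $[Z]$ vanishes rationally. Make $s$ smooth near $Z'$. Locally $Z'$ is a graph over finitely many $L^2$ coordinates of a slice. So $s|_{Z'}$ extends to a bounded section $w_1$, supported in level zero, which is smooth and continuous in our sense. Add such sections $w_2,\dots,w_n$ spanning the cokernels of $s-tw_1$ along $(Z\times[0,1])\cup(Z'\times\{1\})$.

A stabilization of our system is homotopic to the system $s=\sum z_iw_i$, $z=0$. The solution set of the first equation is an oriented manifold near the compact set just described. So it contains a compact neighborhood $D$ of $Z$, a manifold with boundary, in which $[Z]$ vanishes rationally. The map $z\colon(D,\partial D)\to(\R^n,\R^n\setminus0)$ defines a stable cohomotopy class of $(D,\partial D)$. Its image in $H^n(D,\partial D;\Q)$ is dual to $[Z]$, so it has finite order. Stabilize by a map $\psi$ whose degree is this order, with $k'$ so large that we are in the stable range. For a large ball $B\subset\R^{k'}$, the map $(z,\psi)$ on $D\times B$ is then homotopic relative to the boundary to a map without zeros. Extend this change of the finite dimensional equations by zero to the remaining solutions of the first equation, and then to the whole space.
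\end{proof}

Let $\A$ be the free graded commutative $\Q$--algebra on symbols $\tau_d(\xi)$ of degree $d>0$, linear in $\xi\in H^*(Y;\Q)$, with $d\equiv\deg\xi$ modulo $2$. Given a family $\E$ of bundles on $Y$, we read $\tau_d(\xi)$ as the degree $d$ part of $(\ch\E\cup\xi)/[Y]$. Thus $\A$ maps to the cohomology of the free pairs of level zero.

Suppose that the non-free solutions of a system form a set $Z$ of level zero, and that each has stabilizer $S^1$. Along $Z$ the linearized equations split. The part of weight zero gives $Z$ a fundamental class, and the part of weight one has a complex index bundle $\nu$. Add the equation $\rho=\eps$, where $\eps$ is small and $\rho\geq0$ is a continuous function vanishing exactly on $Z$. This gives a bubble-free system on free pairs, the \emph{link} of $Z$. For an equivariant cohomology class $x$ we have
\begin{equation}\label{link}
\int_{\text{link}}x=\pm\Res\int_Z x(u)\,\eu(-\nu),\qquad \eu(V)=\sum_{i\geq0} c_i(V)\,u^{\rk V-i}.
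\end{equation}
Here $u$ is the Chern class of a line bundle of weight one, which we use to untwist $\nu$. The polynomial $x(u)$ is the restriction of $x$ to $Z$, and $\Res$ is the coefficient of $u^{-1}$. Indeed, after equivariant smoothing and finite dimensional reduction, \eqref{link} is the formula for integrating an Euler class over a projective bundle (cf.\ \cite{FL01}).

The next lemma says that a homotopy cannot kill a homology class by passing through bubbles. The idea is to raise the rank until bubbling has very large codimension.

\begin{lemma}\label{stab}
Suppose that a bubble-free system on an open set of free pairs is homotopic, on that set, to a system without solutions. Then its fundamental class annihilates every polynomial in $\A$ and in Chern classes of line bundles on that set.
\end{lemma}

\begin{proof}
Let $d$ be the index and $r$ the rank. On level $\ell$ the index is $d-(4r-2)\ell$. Suppose first that $4r-2>d+1$. The solutions of the homotopy with the largest $\ell$ form a compact set. If $\ell>0$, a small generic perturbation on this level, extended by Lemma \ref{ext}, removes them. Repeating this gives a compact null-cobordism in level zero. It therefore suffices to construct a system of rank $r+1$ satisfying the same hypotheses, with the same index, and realizing the same numbers.

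Let $\lambda$ be a line bundle whose Chern class is a large multiple of a class of negative square. Let $A_\lambda$ be a connection on it with harmonic curvature. On direct sums $x\oplus A_1$, with $A_1$ near $A_\lambda$, impose the given homotopy on $x$. Impose also that $A_1-A_\lambda$ has no harmonic part, and that $\F_{A_1}=\eta_1$ for a new unknown $\eta_1\in\cH$. These last equations have the single nondegenerate solution $A_\lambda$. Let $Z$ be the total solution set. Extend the equations and the bundles to a neighborhood of $Z$ in rank $r+1$. If non-free solutions converge to a point of $Z$, their subbundles $E_\Psi^\perp$ converge to $\lambda$, so they are eventually direct sums as above. Hence all solutions near $Z$ and not in $Z$ are free.

Let $U$ be the lowest eigenspace of $\nabla^*\nabla$ on $\mathrm{Hom}(\lambda,E\oplus\lambda)$, with $A_\lambda$ on the source. Along $Z$ it is the kernel. It has dimension one there, because $A_\lambda$ has too much energy to be a summand of $x$. Eigenvalues and spectral projections are continuous in our topology: points have zero capacity, and by Kato's inequality sections bounded in $W^{1,2}$ cannot concentrate in $L^2$. So $U$ is a line bundle of weight one near $Z$. Along $Z$ the new universal bundle is $\widetilde\E=\E\oplus(\lambda\otimes U)$.

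The rank $n$ of $\nu$ is $-(r-\frac12)\lambda^2$ plus terms of lower order in $\lambda$, so $n\geq1$. Add the equation that the distance to $Z$, time included, equals a small $\eps$. Add also the zero section of $U^{\oplus(n-1)}$ to $Q$. We obtain a homotopy on free pairs, of index $d$, which is bubble-free at time $0$ and has no solutions at time $1$. In the given polynomial replace $\ch\E$ by $\ch\widetilde\E-\ch(\lambda\otimes U)$. By \eqref{link}, its value on the new system is its value on the old one, up to sign.
\end{proof}

\subsection{A relation between consecutive ranks}

Call $L\in H^2(Y;\Z)$ basic if $S^\pm\otimes L$ is, and write $SW(L)$ for its invariant. We assume from now on that $K$ and all basic classes lie in a saturated isotropic subgroup $\Lambda\subset H^2(Y;\Z)$. Fix $f\in\Lambda$ and $c_0\in H^2(Y;\Z)$ with $c_0\cdot f=1$. Let $\cV_r$ be the set of types of rank $r$ with $c\in c_0+\Lambda$. We identify $L\in\Lambda$ with the type $(1,L,0)$, and write $\cO=(1,0,0)$.

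The \emph{instanton system} of $v\in\cV_r$ is the equation $\F_A=\eta\otimes1$ on $\cB(v)\times\cH$. Its solutions are irreducible, by the choice of metric and because $c\cdot f=1$. We regard it as a system on irreducible connections. It has index $2\delta(v)+b_1$, and it has no solutions if $\delta(v)<0$.

Since $c\cdot f=1$, we can normalize the universal bundle by the condition $\tau_2(f)=0$. Then $\A$ surjects onto the rational cohomology of the irreducible connections of level zero, by Thom's computation of the cohomology of $\mathrm{Map}(Y,BU(r))$ (see \cite[Section 2]{AB83}). For $x\in\A$, let $x_v(u)\in\A[u]$ be the result of tensoring a family of type $v$ with a line bundle of Chern class $u$. For $\lambda\in\Lambda$, let $I_\lambda$ be the index bundle of the Dirac operator on $\E\otimes\lambda$. We have
\begin{equation}\label{index}
\ch I_\lambda=\big(\ch\E\cup(1+\lambda-K/2)\big)/[Y].
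\end{equation}

We call $v=(r,c,h)$ \emph{clean} if the instanton system of $(r,c,h+1)$ is null. In that case Lemma \ref{loc} gives a homotopy from a stabilization of the instanton system of $v$ to a bubble-free system. Fix one. Let $\la x\ra_v$ be the value of $x\in\A$ on the fundamental class, divided by the degree of the stabilization. If $\delta(v)<2r$ there are no solutions of positive level, and we use the instanton system itself. By Lemma \ref{obs}, if $v$ is clean and $\la\cdot\ra_v=0$, its instanton system is null.

\begin{proposition}\label{rel}
Let $v\in\cV_{r+1}$. Suppose that $v$ is clean and that $v-L$ is clean for every basic class $L$. Then for all $x\in\A$,
\begin{equation}\label{wall}
\Res\la x_v(u)\eu(-I_0)\ra_v=\sum_L \pm\, SW(L)\,\Res\la x_{v-L}(u)\eu(I_{K-2L})\ra_{v-L}.
\end{equation}
The signs are determined by comparing the chosen orientations for $v$, $L$ and $v-L$ at a direct sum.
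\end{proposition}

\begin{proof}
On $\cC(v)\times\cH$ consider the equations
\[ \F_A=\mu(\Psi)+\eta\otimes1,\qquad D_A\Psi=0. \]
Their solution set is compact, also after any bounded perturbation. Indeed, the harmonic part $\gamma$ of $\tr_E\F_A$ is fixed by $c$, which expresses $\eta$ through $\tr_E\mu(\Psi)$. The part $\mu_0$ of $\mu(\Psi)$ that is traceless on $E$ satisfies $|\mu_0|^2\geq|\Psi|^4/4$. So \eqref{weitz} bounds $\|\Psi\|_{L^4}$, and hence $\eta$.

Let $\cY_j$ be the set where $\rk E_\Psi=j$. In Steps 1 and 2 we remove the unwanted non-free solutions by perturbations in $\cE'$. These preserve the equation $\F_A=\eta\otimes1$ on $E_\Psi^\perp$. We stabilize whenever necessary.

\smallskip\noindent\emph{Step 1.} On $\cY_1$ we have $E=L\oplus E'$, and only finitely many $L$ occur among the solutions. The equation on $E'$ forces $\eta$ to equal a form $\eta_L$ determined by $c-L$. We may replace $\eta$ by $\eta_L$ in the equations on $L$, since this does not change the solutions. They become the Seiberg--Witten equations, which have no reducible solution because $c\neq(r+1)L$ rationally. If $L$ is not basic they are null, by Lemma \ref{obs}. Apply the null-homotopy to the summand $L$, leaving $E'$ alone, and use Lemma \ref{loc}. Only basic classes now remain. For these $v-L\in\cV_r$. So every solution in $\cY_0\cup\cY_1$ has $E_\Psi^\perp$ irreducible.

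\smallskip\noindent\emph{Step 2.} We remove the solutions in $\cY_j$ for $j=2,\dots,r$ in turn. Since $b^+>1$, there is a nonzero $H\in\cH$ no nonzero multiple of which is the self-dual part of a rational class. On $\cY_j$ let $\F_1$ be the restriction of $\F_A$ to $E_\Psi$. Choose $\theta=\pm1$, depending only on $c_1(E_\Psi)$, with $\theta\la\tr\F_1,H\ra\geq0$. Deform the equation on $E_\Psi$ to
\[ \F_1=\mu(\Psi)+(\eta-t\theta H)\otimes1+P',\qquad 0\leq t\leq R, \]
where $P'$ is the bounded perturbation made so far.

The total solution set is bounded, and we claim that it is compact. Suppose that it has a limit with $\rk E_\Psi<j$. Then $E_\Psi^\perp$ splits into two nonzero summands, on which $\F_A$ equals $\eta-t\theta H$ and $\eta$. The choice of $H$ forces $t=0$. But there is no solution with $\rk E_\Psi<j$ and $E_\Psi^\perp$ reducible.

Next let $t=R$. The harmonic part of $\tr\F_1$ is $\gamma-(r+1-j)\eta$. Hence
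\[ \la\F_1,\mu(\Psi)\ra=\|\F_1\|^2+(r+1-j)\|\eta\|^2-\la\gamma,\eta\ra+R\theta\la\tr\F_1,H\ra-\la\F_1,P'\ra. \]
By \eqref{weitz} this is at most $C(1+\|\mu(\Psi)\|)\leq C'(R+\|\F_1\|+\|\eta\|)$. Thus $\|\F_1\|+\|\eta\|=O(\sqrt R)$, and so $\|\mu(\Psi)-R\theta H\otimes1\|=O(\sqrt R)$. At a point of $Y$, let $s\in S^+$ be a unit eigenvector of $\theta H$ with eigenvalue $|H|/\sqrt2$. As $j\geq2$, there is a unit vector $w\in E_\Psi$ with $s\otimes w\perp\Psi$. The form $\mu(\Psi)$ is nonpositive on $s\otimes w$. Therefore $|\mu(\Psi)-R\theta H\otimes1|\geq R|H|/\sqrt2$ everywhere. So there are no solutions for large $R$, and Lemma \ref{loc} applies.

\smallskip\noindent\emph{Step 3.} Apply Lemma \ref{loc} to the homotopies chosen for $v$ on $\cY_0$, and for $v-L$ on the summand $E'$. Along them $E_\Psi^\perp$ is irreducible, so all nearby non-free pairs are of the same kind. Now the non-free solutions have level zero and stabilizer $S^1$. Increasing $\eps$ beyond the maximum of $\rho$ deforms their link, on free pairs, to a system without solutions. By Lemma \ref{stab}, the residues \eqref{link} sum to zero.

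On $\cY_0$ we have $\nu=I_0$. For a basic class $L$, the Seiberg--Witten moduli space has dimension $L^2-K\cdot L=0$, so it contributes the factor $SW(L)$. The weight one part consists of the Dirac operator on $E'$ and the operator $d^*+d^+$ on $\mathrm{Hom}(L,E')$. Since $\chi=\sigma=0$, the index theorem gives
\[ \ch\nu=\big(\ch\E'\cup(1-K/2-2(1-L))\big)/[Y]=-\ch I_{K-2L}. \qedhere \]
\end{proof}

We will use \eqref{wall} with the following test classes. Given $y\in\A$, a type $w$ and $k\geq0$, put $x=y_w(-\tau_2(f))\,\tau_2(f)^k$. On normalized families of type $w$ we have $x_w(u)=yu^k$, so
\begin{equation}\label{test}
\Res\la x_w(u)\eu(V)\ra_w=\la y\,c_{k+1+\rk V}(V)\ra_w .
\end{equation}

\subsection{Almost flat instantons}

Now let $Y=X$ be as in Theorem \ref{asph}, with its canonical spin$^c$ structure. By Taubes \cite{Ta94,Ta96}, $SW(0)=\pm1$, and every nonzero basic class is dual to a $J$--holomorphic curve, for any compatible $J$. In particular it has positive area. For generic $J$ all irreducible curves have nonnegative square, as $X$ is minimal. Hence basic classes intersect nonnegatively. Since $K-L$ is basic along with $L$, and $K^2=0$, all these intersection numbers vanish. Every component $C$ of these curves thus has $C^2=K\cdot C=0$, and is the image of a torus or a sphere.

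Let $\Lambda$ be any saturated isotropic subgroup of positive rank containing the basic classes. Let $c_0$ be any class which is positive on the nonzero basic classes and takes the value $1$ on some $f\in\Lambda$. Put $m=c_0\cdot K\geq0$. We orient the instanton systems by deforming $d^*+d^+$ to a $J$--linear operator. The signs in \eqref{wall} are then given by the parity of an index, so they do not depend on the torsion part of $L$.

Tensoring with $\lambda\in\Lambda$ sends $v$ to $v\otimes\lambda=(r,c+r\lambda,h+c_0\cdot\lambda)$. It preserves $\delta$ and the oriented instanton system, and we choose the functionals $\la\cdot\ra_v$ compatibly with it. For $L\in\Lambda$ we have
\begin{equation}\label{deltas}
\begin{gathered}
\delta(v+\cO)=\delta(v)-2h,\qquad \delta(v+\cO-L)=\delta(v)-2c_0\cdot L,\\
\delta(v-L)=\delta(v)+2h-2c_0\cdot L .
\end{gathered}
\end{equation}

\begin{theorem}\label{flat}
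There is a constant $B$ such that for every $r$ there is a clean type $v\in\cV_r$ with $\delta(v)\leq B$ and $\la\cdot\ra_v\neq0$.
\end{theorem}

\begin{proof}
Let $\cS\subset\A$ be generated by the $\tau_d(\xi)$ with $\xi=1$ or $\xi\in\Lambda$. Equivalently, it is generated by the Chern classes of the $I_\lambda$. For $n\leq\infty$ let $\A_n$ be the $\cS$--module generated by the elements of degree at most $n$. It is preserved by tensoring with $\lambda\in\Lambda$, by taking coefficients of $x_v(u)$, and by forming the test classes in \eqref{test}.

For fixed $n$, call a type \emph{inactive} if it is clean and $\la\A_n\ra_v=0$, and \emph{active} otherwise. Let $\delta_r(n)\geq0$ be the least value of $\delta$ on the active types in $\cV_r$, and put $\delta_r=\delta_r(\infty)$. Types in $\cV_r$ with $\delta<\delta_r$ have null instanton systems, so those with $\delta<\delta_r+2r$ are clean. We have to show that $\delta_r$ is bounded.

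Let $v$ be clean and $y\in\A_n$. Proposition \ref{rel} and \eqref{test} give two rules.
\begin{enumerate}
\item[(a)] If $r\geq2$ and $v-L$ is inactive for all basic $L$, then $\la y\,c_i(-I_0)\ra_v=0$ for $i>\rk(-I_0)=m/2-h$.
\item[(b)] If $v+\cO$ is inactive, and so is $v+\cO-L$ for all basic $L\neq0$, then $\la y\,c_i(I_K)\ra_v=0$ for $i>\rk I_K=m/2+h$.
\end{enumerate}

Suppose that $\delta_r(n)$ is attained by a clean type $v$. Then the types $v+\cO-L$ in (b) are inactive, by \eqref{deltas}. Tensoring with a multiple of $f$, we can arrange $h=-m/2-1$. Then (b) with $i=0$ shows that $v+\cO$ is active. If we arrange $h=m/2+1$ instead, (a) shows that some $v-L$ is active. Thus
\begin{equation}\label{step}
\delta_{r\pm1}(n)\leq\delta_r(n)+m+2 .
\end{equation}
In rank one the moduli space is the Picard torus, so $\delta_1=0$. Hence all $\delta_r$ are finite.

Put $D=2(2m+4)^2(1+\rk\Lambda)$. We claim that if $r\geq2$, if $\delta_r(n)$ is attained by a clean type $v$, and if $\delta_{r\pm1}(n)\geq\delta_r(n)-m-2$, then
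\begin{equation}\label{claim}
2\delta_r(n)+b_1\leq n+D .
\end{equation}
Let $\cJ\subset\cS$ be the ideal of all $s$ with $\la s\A_n\ra_v=0$. By \eqref{deltas}, rule (a) applies to each $v\otimes\lambda$ with $2h<-m-2$, and rule (b) to each with $2h>m+2$. Translated back to $v$, the two rules say the same thing: if $V=\pm I_\lambda$ has rank greater than $m+1$, then $c_i(V)\in\cJ$ for $i>\rk V$.

Let $T=I_f-I_0$. By \eqref{index} it has rank one, $I_\lambda+jT=I_{\lambda+jf}$ rationally, and $c_1(T)=\tau_2(f)\in\cJ$. Let $V=\pm I_\lambda$ be arbitrary. As $c_1(T)\in\cJ$, the class $c_i(V+jT)$ is, modulo $\cJ$, a polynomial in $j$ of degree at most $i/2$. It vanishes at the $i-m-2$ integers $j$ with $m+1<\rk V+j<i$. For $i>2m+4$ it therefore vanishes identically.

So modulo $\cJ$ the total Chern classes of $I_\lambda$ and $-I_\lambda$ both stop at $c_{2m+4}$, and their product is $1$. These are the relations in the cohomology of the Grassmannian of $(2m+4)$--planes in $\mathbb C^{4m+8}$. Hence homogeneous polynomials in the Chern classes of $I_\lambda$ of degree greater than $2(2m+4)^2$ lie in $\cJ$. The algebra $\cS$ is generated by the Chern classes of $1+\rk\Lambda$ of the $I_\lambda$, so $\cS/\cJ$ vanishes above degree $D$. As $v$ is active and its index is $2\delta(v)+b_1$, this proves \eqref{claim}.

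Choose $r_1$ with $2r_1>D/2+2m+4$, and let $r_0$ minimize $\delta_r$ among $r\geq r_1$. Put $n=2\delta_{r_0}+b_1$, so that $\delta_{r_0}(n)=\delta_{r_0}$. In ranks $r\geq r_0$, all types with $\delta\leq\delta_{r_0}+D/2+2m+4$ are clean. Suppose that $\delta_r(n)\leq\delta_{r_0}+D/2$ for some $r\geq r_0$. Then \eqref{step} applies successively in ranks $r$, $r+1$ and $r+2$. It yields the hypotheses of \eqref{claim} in rank $r+1$, whence $\delta_{r+1}(n)\leq\delta_{r_0}+D/2$. By induction $\delta_r\leq\delta_r(n)\leq\delta_{r_0}+D/2$ for all $r\geq r_0$.
\end{proof}

For $2r>B$ these types carry unperturbed instantons, of energy $O(1/r)$ by \eqref{cw}. To exploit this we need two estimates for the traceless curvature $F$, with constants \emph{independent of the rank}. The first is Uhlenbeck's $\eps$--regularity: if $\|F\|$ is small, then
\begin{equation}\label{reg}
\sup|F|\leq C\big(\|F\|+\sup|\nabla_AF^+|\big),
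\end{equation}
and the same holds on interior domains. Its proof by Moser iteration uses only the Bianchi identity, the Weitzenb\"ock formula, the Kato and Sobolev inequalities, and $|[a,b]|\leq2|a||b|$. None of these involves the rank.

For the second, let $S$ be a smooth map of a sphere along which $|F|\leq\eps$. Sweep it out by based loops, indexed by $t\in[0,1]$ and constant at both ends. Their projective holonomies lift to a path $g_t$ in $SU(r)$ from $1$ to the scalar $\zeta=e^{\pm2\pi i\,c\cdot S/r}$. The integral of $a_t=g_t^{-1}\dot g_t$ is, up to sign, the integral of $F$ over $S$, transported to the base point. The difference $g_1-1-\int a_t=\int(g_t-1)a_t$ has trace norm at most $C\eps^2$. Taking traces gives $r|\zeta-1|\leq C\eps^2$, which forces $\zeta=1$ when $\eps$ is small. Then
\begin{equation}\label{sphere}
c\cdot S\equiv0\pmod r\qquad\text{and}\qquad\Big|\int_0^1 a_t\,dt\Big|\leq C\eps^2 .
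\end{equation}

\begin{proof}[Proof of Theorem \ref{asph}]
Let $S$ be a spherical class. Let $v=(r,c,h)$ attain $\delta_r$, twisted so that $0\leq h<1$. Fix $\lambda\in\Lambda$ with $c_0\cdot\lambda\leq-m-2$. By rule (b), $v\otimes\lambda+\cO$ is active, and its $\delta$ is bounded independently of $r$. For large $r$, \eqref{reg} and \eqref{sphere} show that $r+1$ divides $(c+r\lambda)\cdot S$. Comparing two choices of $\lambda$ and letting $r\to\infty$, we find $\Lambda\cdot S=0$. The same estimates for $v$ then show that all large $r$ divide $c\cdot S=c_0\cdot S$. So $c_0\cdot S=0$. The permitted classes $c_0$ span $H^2(X;\Q)$, and therefore $S$ is rationally trivial.
\end{proof}

\subsection{Invariance under $s$--cobordism}

\begin{proposition}\label{inv}
Let $M$ be smoothly $s$--cobordant to $X$, and fix generic metrics on both. There is $\kappa>0$ such that for all $r$ and all $v\in\cV_r$ with $\delta(v)<\kappa r$, the functionals $\la\cdot\ra_v$ of $X$ and $M$ agree. This holds for orientations on $M$ whose direct sum signs agree with those of $X$, up to a sign depending only on the ranks.
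\end{proposition}

\begin{proof}
The cobordism has a middle level $W=X\#n(S^2\times S^2)=M\#n(S^2\times S^2)$. Let $a_i,a_i'$ be the factors in the first decomposition and $b_i,b_i'$ those in the second. We can arrange that the intersection number of $a_i$ and $b_j$ in $\Z[\pi_1]$ is $\delta_{ij}$ \cite[Section 7.1]{FQ90}. By Theorem \ref{asph}, $H^2(X;\Q)$ and $H^2(M;\Q)$ both pull back to the classes on $W$ that vanish on spheres. So types and elements of $\A$ have the same meaning on $W$ from either side.

Consider families $(S_1,\dots,S_n)$, where $S_i$ is a real linear combination of immersed spheres joined by paths to a point $x_i$. Call such a family \emph{positive} if its equivariant intersection matrix differs from $a\cdot\mathrm{Id}$, for some $a>0$, by a matrix of $\ell^1$ norm less than $a$. For small $t>0$, the straight paths through
\[ (a_i+ta_i'),\qquad(a_i+tb_i),\qquad(b_i+ta_i),\qquad(b_i+tb_i') \]
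consist of positive families. Along the way we move $x_i$ from $a_i\cap a_i'$ to $b_i\cap b_i'$. We also move the metric from a connected sum metric for $X$ to one for $M$.

Let $A$ be a connection of type $v$ on $W$, and let $\xi=(\xi_i)$ with $\xi_i\in\mathfrak{su}(E_{x_i})$. On the normal disc bundle of each sphere in $S_i$, extend $\xi_i$ to a section $\tilde\xi$ by parallel transport along fixed local families of paths, patched by a partition of unity. Multiply by a Thom form, push forward to $W$, and sum with the coefficients of the $S_i$. This gives a $2$--form $\Theta=\Theta_A(\xi)$ with values in $\mathfrak{su}(E)$. We add $\xi$ to the unknowns of the instanton system on $W$, and replace its traceless part by
\begin{equation}\label{mod}
(F-\Theta)^+=0 .
\end{equation}
This is a compact perturbation, and its solutions are smooth by elliptic bootstrapping.

Put $\eps=\|F\|+|\xi|$. The disc bundles are simply connected, so $|\nabla_A\tilde\xi|\leq C|\xi|\sup|F|$. For a solution with $\eps$ small, \eqref{reg} therefore gives $\sup|F|\leq C\eps$. The form $\la F,\tilde\xi\ra$ has differential $O(\eps^3)$, and by \eqref{sphere} its integral over the sphere is $O(\eps^3)$. Hence $\int\la F\wedge\Theta\ra=O(\eps^3)$. Up to $O(\eps^3)$, the integral $\int\la\Theta\wedge\Theta\ra$ is the value on $\xi$ of the intersection matrix, with each homotopy class replaced by the holonomy along a fixed representative. By positivity it is at least $a'|\xi|^2-C\eps^3$, with $a'>0$. As $F-\Theta$ is anti-self-dual, \eqref{cw} gives
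\[ \|F-\Theta\|^2+a'|\xi|^2\leq4\pi^2\delta(v)/r+C\eps^3 . \]
So there are $\eps_0<1$ and $C$, independent of $v$, such that
\begin{equation}\label{gap}
\eps\leq\eps_0\quad\Longrightarrow\quad\eps^2\leq C\delta(v)/r .
\end{equation}
The constants are uniform along our path. They remain so when we shrink the necks at either end, since there the argument uses only $\|F\|$ and fixed neighborhoods of the two factors of each summand.

If $\delta(v)/r$ is small, the solutions with $\eps<\eps_0$ thus form a compact set over any such path; there is too little energy for a bubble. A solution with noncentral stabilizer gives an anti-self-dual class $\alpha-\sum t_iS_i$, where $\alpha$ is rational, $\alpha\cdot f\neq0$ and $t_i\in\R$. This class is nonzero, as $S_i\cdot f=0$. It can be anti-self-dual only in codimension $b^+(W)-n\geq2$ in the space of metrics \cite[Section 4.3]{DK90}, so a generic path avoids such solutions. Hence the values of $\A$ on the fundamental class of \eqref{mod} are constant along the path.

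Now fix $v$ and shrink the necks at the first end. The solutions converge, without loss of energy, to instantons on $X$ and to solutions on the trivial bundle over each $S^2\times S^2$. By \eqref{gap} with $\delta=0$, the latter are the product connection with $\xi_i=0$. This solution is isolated. It is unobstructed, because $\xi_i$ spans $H^+(S^2\times S^2)\otimes\mathfrak{su}(r)$, and its stabilizer absorbs the gluing parameter. The connected sum construction \cite[Section 7.2]{DK90} therefore identifies finite dimensional reductions of \eqref{mod} and of the instanton system of $X$, together with their universal bundles. The same applies to $M$ at the other end.

On determinant lines these identifications are excision isomorphisms. We use them to transport orientations from $X$ to $M$. Excision commutes with direct sums and is complex linear on the off-diagonal part, which gives the last assertion.
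\end{proof}

\begin{proof}[Proof of Theorem \ref{cob}]
Give $M$ the spin$^c$ structure corresponding to the canonical one of $X$. Choose $\Lambda$ to contain the basic classes of both manifolds. Choose $c_0$ as before, and so that it separates these classes modulo torsion. Let $r$ be a large prime. Then types of rank $r$ that differ by a torsion class differ by tensoring with a flat line bundle, so they have the same functional. In \eqref{wall} we may thus sum $SW(L)$ over cosets of the torsion subgroup. Let $a(L)$ be the difference of these sums for $X$ and $M$, taken with the sign that Proposition \ref{inv} provides for this $r$.

Suppose that $a\neq0$, and let $L_0$ minimize $c_0\cdot L$ on its support. Let $v\in\cV_r$ attain $\delta_r$, twisted so that $\rk I_{K-2L_0}=-1$. Put $w=v+L_0$. The type $w$ and the types $w-L$, for $L$ basic, have $\delta$ bounded independently of $r$. So they are clean on both manifolds, and Proposition \ref{inv} applies to them. Subtract the relations \eqref{wall} for $w$ on $X$ and on $M$. The left sides cancel. If $a(L)\neq0$ and $L\neq L_0$, then $\delta(w-L)=\delta_r-2c_0\cdot(L-L_0)<\delta_r$, so this term vanishes. By \eqref{test} we are left with $a(L_0)\la y\ra_v=0$ for all $y\in\A$, a contradiction.
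\end{proof}

\subsection{Circle bundles}

\begin{proof}[Proof of Theorem \ref{main}]
Orient $M$ so that the homotopy equivalence has degree one. As $M$ is parallelizable, $X$ and its finite covers are spin, hence minimal, and have $\chi=\sigma=0$. Let $e$ be the Euler class and $\phi=p_*[\omega]$. Classes pulled back from $N$ have square zero, so $\phi\neq0$ by the Gysin sequence. The nonfibered classes form a finite union of rational polyhedral cones \cite{Th86}, and being symplectic is an open condition. To prove that $\phi$ is fibered we may therefore assume that $[\omega]$ is integral. We may also pass to finite covers of $M$, which are again circle bundles, since a class is fibered if its pullback is. We refer to \cite{AFW15} for the facts on $3$--manifold groups used below.

If $N$ is not prime,then by residual finiteness it has finite covers with arbitrarily many $S^1\times S^2$ summands. In such a cover, some rationally nontrivial spherical class is killed by $e$, and it lifts to the total space. This contradicts Theorem \ref{asph}. If $N$ is $S^1\times S^2$, or is aspherical with virtually solvable fundamental group, then every nonzero class is fibered. In all other cases $N$ is aspherical and has finite covers with arbitrarily large $b_1$. So for both $\phi$ and the canonical class, it remains to treat an aspherical $M$ with $b_1(M)\geq3$.

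The group $\pi_1(M)$ is torsion-free and satisfies the Farrell--Jones conjecture, by \cite{BFL14} and the inheritance properties for extensions. Hence $X$ and $M$ are topologically $s$--cobordant, compatibly with the homotopy equivalence; this needs surgery only in dimension five. The obstruction to smoothing the cobordism relative to its boundary lies in $H^3(M;\Z/2)$ \cite{KS77}. The group $\pi_1(N)$ is good in the sense of Serre, and so is its extension $\pi_1(M)$. So the obstruction dies in a finite cover, and we may assume that the $s$--cobordism is smooth. After a further cover, $e$ is zero or nontorsion, as in \cite{FV11b}.

We check the hypothesis of Theorem \ref{cob}. By the adjunction inequality, the first Chern class of a basic spin$^c$ structure on $M$ vanishes on the tori lying over loops in $N$. So these classes are pulled back from $N$. They are therefore pairwise orthogonal, and their moduli spaces have dimension zero. By \cite{Ba03}, each is the pullback of the Chern class of a spin$^c$ structure on $N$ with nonzero invariant. Such a class is bounded by the Thurston norm \cite{Kr98}, which vanishes on every class represented by a map of a torus or sphere \cite{Ga83}. We saw that the basic classes of $X$ are sums of classes represented by such maps. So the hypothesis holds, and $X$ and $M$ have the same Seiberg--Witten polynomial up to sign.

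By Taubes' theorem on $X$, the specialization $\sum SW_M(\mathfrak s)\,t^{c_1(\mathfrak s)\cdot[\omega]/2}$ has lowest coefficient $\pm1$. By \cite{Ba03,MT96} it equals the Alexander polynomial $\Delta_{N,\phi}$, up to a unit and the factor $(t^{\mathrm{div}\,\phi}-1)^2$. So $\Delta_{N,\phi}\neq0$. The same argument applies to a cofinal family of finite covers of $N$, and by transfer the conclusion holds for all finite covers. But by \cite{FV13}, a nonfibered class has vanishing Alexander polynomial on some finite cover. Hence $\phi$ is fibered.

By \cite{FV12}, a class of positive square on $M$ whose image under $p_*$ is fibered contains a symplectic form. Finally, on the covers considered above, Taubes' theorem identifies the canonical class of either form with the unique term of the Seiberg--Witten polynomial on which $[\omega]$ is largest. So the two canonical classes agree modulo torsion.
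\end{proof}

We close with a limitation and a conjecture. The isotropy hypothesis in Theorem \ref{cob} keeps all terms of \eqref{wall} at small energy on both manifolds, and we have not been able to remove it. The formula of Mari\~no and Moore \cite{MM98} suggests that it is unnecessary. For $\chi=\sigma=0$ it predicts that the counts of flat $PU(r)$ connections are governed by the values of the Seiberg--Witten polynomial at $r$--th roots of unity, as in Kronheimer's computation \cite{Kr05}. We conjecture that the Seiberg--Witten polynomial is an $s$--cobordism invariant of all $4$--manifolds with $\chi=\sigma=0$ and $b^+>1$.

\end{document}
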